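# Gel'fand's inverse problem under a lower Ricci curvature bound in dimension three

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the heat kernel on any open subset determines a compact RCD(K,3) space up to a measure-preserving isometry. The same holds for compact RCD(K,N) spaces of essential dimension at most two. As a consequence, Gel'fand's inverse problem is stable for closed three-manifolds under a lower Ricci bound and an upper diameter bound alone, with collapse allowed. This settles in dimension three both problems posed by Honda and Lu. The main step is Tataru's unique continuation theorem for these spaces, whose singular sets may be dense. It includes weak unique continuation for harmonic functions on RCD(K,3) spaces.

## 1. Introduction

Under a lower Ricci bound, the spectrum and the heat kernel depend continuously on the space, by work of Cheeger–Colding [CC] and Ding [Di]. Gel'fand's inverse problem asks for a converse in which the heat kernel is observed only locally. Suppose that a map $\psi:B\to M_2$, defined on a ball $B\subset M_1$, satisfies
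$$1-\delta\le \frac{p_{M_2}(\psi(y),\psi(z),t)}{p_{M_1}(y,z,t)}\le 1+\delta\qquad (y,z\in B,\ \delta\le t\le 1).\tag{1.1}$$
Honda and Lu [HL] posed the following question.

**Problem A.** *For closed $n$-manifolds with $\mathrm{Ric}\ge K$ and $\operatorname{diam}\le D$, does (1.1) with small $\delta$ force $M_1$ and $M_2$ to be Gromov–Hausdorff close?*

Anderson, Katsuda, Kurylev, Lassas and Taylor [AKKLT] proved stability under two-sided Ricci bounds and a lower bound on the injectivity radius. Honda and Lu replaced the latter by a lower volume bound, and [KLLY] treats collapse with bounded sectional curvature. In each case an upper curvature bound makes the limit spaces regular on an open set of full measure. We answer Problem A in dimension three with no additional hypothesis.

**Theorem 1.1.** *For all $K\in\mathbb R$ and $D,r,\epsilon>0$ there is $\delta>0$ with the following property. Let $M_1,M_2$ be closed connected Riemannian manifolds of dimension at most three, with $\mathrm{Ric}\ge K$ and $\operatorname{diam}\le D$. If $\psi$ satisfies (1.1) on a ball of radius $r$, then $\psi$ extends to an $\epsilon$-Gromov–Hausdorff approximation $M_1\to M_2$. Any two $\delta$-approximations extending $\psi$ are uniformly $\epsilon$-close.*

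By compactness, this reduces to a uniqueness question for limit spaces, also posed in [HL].

**Problem B.** *Is a compact $\mathrm{RCD}(K,N)$ space determined by its heat kernel on $V\times V\times\mathbb R_+$, for any nonempty open $V$?*

For smooth manifolds, uniqueness follows from the Boundary Control method of Belishev and Kurylev [BK] and Tataru's unique continuation theorem [Ta]. Honda and Lu proved it for spaces containing a weakly convex open Lipschitz Riemannian manifold of full measure. We assume no regularity.

**Theorem 1.2.** *Let $X_1,X_2$ be compact $\mathrm{RCD}(K,N)$ spaces, $N<\infty$. Assume that $N\le3$, or that $X_1$ has essential dimension at most two. Let $V\subset X_1$ be open and nonempty, and let $\psi:V\to X_2$ satisfy*
$$p_{X_2}(\psi(y),\psi(z),t)=p_{X_1}(y,z,t)\qquad(y,z\in V,\ t>0).$$
*Then $\psi$ extends to a unique measure-preserving isometry $X_1\to X_2$.*

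The obstacle is unique continuation, which can fail for metrics that are merely Hölder continuous [Pl]. Deng and Zhao proved weak unique continuation on $\mathrm{RCD}(K,2)$ spaces using isothermal coordinates, and showed that the strong form fails on an $\mathrm{RCD}(K,4)$ space [DZ1, DZ2]. As far as we know, even the first part of the next theorem was open for $N=3$.

**Theorem 1.3.** *Let $X$ be a compact $\mathrm{RCD}(K,N)$ space with $N\le 3$ or with essential dimension at most two.*

1. *If $\Delta f+\lambda f=0$ on a connected open set, $\lambda\ge0$, and $f$ vanishes on a nonempty open subset, then $f\equiv0$.*
2. *If $u(t)=\cos(t\sqrt{-\Delta})f+\frac{\sin(t\sqrt{-\Delta})}{\sqrt{-\Delta}}g$, with $f,g\in L^2(X)$, vanishes on $(-T,T)\times U$ for an open set $U$, then $u=0$ on $\{(t,y):|t|+\mathsf d(y,U)<T\}$.*

We do not resolve Problem A for $n\ge4$, or Problem B outside the stated classes. The constant $\delta$ in Theorem 1.1 is not effective.

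The proof starts from Bochner's inequality: in harmonic coordinates, the Laplacian of the metric is a measure. On a typical ball of radius $s$, its scale-invariant mass is of order $s^2$. In dimension three, an approximate Bianchi identity carries this bound down to scale $e^{-c/s}$. The same identity shows that a logarithmic potential of the measure is convex enough to correct a Carleman weight (Section 3 and Appendix A).

Thus, at frequency $\Lambda$, smallness of a wave propagates over a distance of order $1/\log\Lambda$, at the cost of dividing $\Lambda$ by a constant. These distances form a divergent harmonic series, so smallness travels along almost every geodesic (Section 4). Sections 5 and 6 deduce Theorems 1.2 and 1.1.

Several ingredients have precedents. Combining Gaussian averages in time with a complex maximum principle is Tataru's idea, and iterating on low frequencies is due to Laurent–Léautaud [LL] and Bosi–Kurylev–Lassas [BKL]. Osgood-type divergence appears in Jeznach's work on elliptic equations [Je]. The special role of Newtonian potentials in dimension three goes back to Sawyer [Sw]. Our excess decay follows the pattern of [DM], and Step 3 of Proposition 3.1 adapts the classical monotonicity formula for divergence-free tensors. Integral bounds for scalar curvature on smooth three-manifolds are studied in [MW].

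## 2. RCD spaces

### 2.1. Known results

Let $(X,\mathsf d,\mathfrak m)$ be an $\mathrm{RCD}(K,N)$ space with essential dimension $n$ and regular set $\mathcal R_n$ [BS]. We may assume $N\ge3$. Write $(f)_B$ for the mean of $f$ over $B$, and $K^-=\max(-K,0)$.

We freely use local doubling, the Poincaré inequality, Gaussian bounds, Varadhan's asymptotics, compactness, and convergence of heat kernels; see [HL, §2]. We also need the following facts.

**(F1) Elliptic estimates.** Let $B$ have radius $\rho$, with $\rho^2K^-\le1$ and $4B\ne X$. By [Ji],
$$\sup_B(|f|+\rho|\nabla f|)\le C\big((|f|)_{2B}+\rho^2\sup_{2B}|\Delta f|\big).$$
If $f\in H_0^{1,2}(B)$ and $\Delta f$ is a finite measure, Stampacchia's duality and truncation argument gives
$$(|f|^q)_B^{1/q}+\rho(|\nabla f|)_B\le C\rho^2\frac{|\Delta f|(B)}{\mathfrak m(B)},\qquad 1\le q<\frac N{N-2}.$$

**(F2) Second-order calculus** [Gi, Sa]. The tangent module has dimension $n$. For a harmonic map $x=(x^1,\dots,x^n)$, put $G^{ab}=\langle\nabla x^a,\nabla x^b\rangle$. Then $G\in H^{1,2}_{\rm loc}$, and $\Delta G$ is a matrix-valued measure with
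$$\Delta G(\xi,\xi)\ge 2\big(|\operatorname{Hess}(\xi\cdot x)|^2+KG(\xi,\xi)\big)\mathfrak m .$$
Moreover $\Delta(f\circ x)=G:\nabla^2f$ and $|\nabla G|\le C|\nabla x||\operatorname{Hess}x|$. Where $|G-I|\le\frac12$, the Koszul formula gives $|\operatorname{Hess}x|\le C|\nabla G|$.

**(F3) Dimension.** The essential dimension is lower semicontinuous under convergence [Ki]. If $n=N$, then $\mathfrak m=c\mathcal H^n$ [BGHZ]. In that case, a harmonic $\delta$-splitting map to $\mathbb R^n$ on a $\delta$-almost Euclidean ball is, for small $\delta$, a homeomorphism from a smaller concentric ball onto an open set. This is the canonical Reifenberg theorem [CJN, HP, HH]. The area formula [AK] applies to the map, with Jacobian $\sqrt{\det G}$.

**(F4) Geodesics** [De]. Geodesics do not branch. Almost every pair of points is joined by a unique geodesic $\gamma_{yz}$, and this geodesic lies in $\mathcal R_n$. On compact $X$ we have the segment inequality
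$$\iint\Big(\int_{\gamma_{yz}}f\Big)\,d\mathfrak m(y)\,d\mathfrak m(z)\le C\int f\,d\mathfrak m,\qquad f\ge0.$$

### 2.2. Charts

**Definition 2.1.** An *$\varepsilon$-chart* on a ball $B$ of radius $\rho$ is a harmonic map $x:B\to\mathbb R^n$ such that
$$(|G-I|^2)_B+\rho^2\frac{|\Delta G|(B)}{\mathfrak m(B)}+\rho^2K^-\le\varepsilon .$$

For $\varepsilon\le1$, such a chart satisfies $|\nabla x|\le C(N)$ on $\frac12B$. It restricts to a $C\varepsilon$-chart on any sub-ball of comparable radius.

For every $\varepsilon>0$, all sufficiently small balls about a given regular point carry $\varepsilon$-charts. Indeed, the splitting maps of [BPS] make the first term small. To control the second, test the Bochner inequality with a cut-off function of bounded Laplacian.

**Lemma 2.2.** *Let $(X_k,o_k)$ be $\mathrm{RCD}(K_k,N)$ spaces of essential dimension $n$, with $K_k^-\to0$ and $\mathfrak m(B_1(o_k))=1$. Let $x_k$ be harmonic and uniformly Lipschitz on $B_{R_k}(o_k)$, where $R_k\to\infty$ and $x_k(o_k)=0$. If $(|G_k-I|)_{B_R(o_k)}\to0$ for every $R$, then $X_k\to\mathbb R^n$, with $x_k$ converging to the identity.*

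*Proof.* Every limit is an $\mathrm{RCD}(0,N)$ space with $n$ harmonic functions whose gradients are orthonormal. These functions split off a factor $\mathbb R^n$. The remaining factor is a point by (F3). ∎

**Lemma 2.3.** *There are $\theta\in(0,\frac12)$, $R_0$ and $\delta_0>0$, depending on $N$, with the following property. Suppose $x$ is harmonic with $|\nabla x|\le C(N)$ on $B_{R_0\rho}(y)$, and $\rho^2K^-+(|G-I|)_{B_{R_0\rho}(y)}\le\delta_0$. Then:*

1. *$|x(z)-x(y)|\ge\frac12\mathsf d(y,z)$ whenever $\rho/2\le \mathsf d(y,z)\le\rho$.*
2. *For every matrix-valued harmonic $h$ on $B_\rho(y)$ there is an affine $\ell$ with*
$$\sup_{B_{\theta\rho}(y)}|h-\ell\circ x|\le\tfrac\theta2(|h|)_{B_\rho(y)},\qquad |\ell(x(y))|+\rho|\nabla\ell|\le C(|h|)_{B_\rho(y)}.$$

*Proof.* In $\mathbb R^n$, the first bound in (2) holds with $C\theta^2$ in place of $\theta/2$. Fix $\theta$ with $C\theta^2<\theta/4$. Both assertions then follow by contradiction from Lemma 2.2 and the stability of harmonic functions. ∎

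## 3. Harmonic charts at small scales

We work in the following setting.

**(S)** The spaces $(X_k,o_k)$ are $\mathrm{RCD}(K_k,N)$, with $n=2$ or $n=N=3$, and $\mathfrak m(B_1(o_k))=1$. The maps $x_k$ are harmonic on $B_{R_k}(o_k)$, where $R_k\to\infty$, with $x_k(o_k)=0$ and $|\nabla x_k|\le C(N)$. There are $\varepsilon_k>0$ and $\Lambda_k\to\infty$ such that
$$K_k^-+\int_{B_{R_k}(o_k)}|G_k-I|^2d\mathfrak m+|\Delta G_k|(B_{R_k}(o_k))\le\varepsilon_k,\qquad \sqrt{\varepsilon_k}\,\log\Lambda_k\to0 .$$

Lemma 2.2 applies. We drop the index $k$, take $k$ large, and write $o(1)$ for quantities tending to zero with $k$. Let $r$ be a fixed multiple of $1/\Lambda$ and put $\mathcal L=\log(1/r)$, so that $\sqrt\varepsilon\,\mathcal L=o(1)$. Implicit constants do not depend on that multiple.

On $B=B_{10}(o)$ define
$$\mathsf R=\Delta G+C_1\varepsilon\,\mathfrak m\, I,\qquad \mu=\operatorname{tr}\mathsf R,\qquad \mathsf T=\tfrac12\mu I-\mathsf R .$$
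By (F2), we can choose $C_1=C_1(N)$ so that $\mathsf R\ge0$ and $\mu\ge(\varepsilon+|\operatorname{Hess}x|^2)\mathfrak m$. Then $|\Delta G|\lesssim\mu$ and $\mu(B)\lesssim\varepsilon$. In the smooth case, to first order, $\mathsf R$ and $\mathsf T$ are multiples of the Ricci and Einstein tensors. Finally, put
$$\Gamma(y)=\sqrt\varepsilon+\int_B\frac{d\mu(z)}{(r+\mathsf d(y,z))^{n-1}} .$$
This function is comparable to a constant on each ball of radius $r$.

**Proposition 3.1.** *Let $y\in B_1(o)$ and $r\le\rho\le1$.*

*(a) We have $\mathfrak m(B_\rho(y))\asymp\rho^n$ and $\mu(B_\rho(y))\lesssim\varepsilon\rho^{n-2}$. Also $|x(z)-x(y)|\ge\frac12\mathsf d(y,z)$ for $z\in B\setminus B_r(y)$.*

*(b) We have $(|G-I|)_{B_\rho(y)}\lesssim\sqrt\varepsilon$ and $(|\operatorname{Hess}x|)_{B_r(y)}\lesssim\Gamma(y)$.*

*(c) Let $n=3$. If a smooth vector field $Y$ is supported in $\{|\xi|\le\frac14\}$ and $|\nabla^iY|\le(r+|\xi|)^{-1-i}$ for $0\le i\le3$, then*
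$$\Big|\int_B\nabla Y(x-x(y)):d\mathsf T\Big|\lesssim\sqrt\varepsilon\,\Gamma(y).$$

*Proof.* Balls are centered at $y$, and $\xi=x-x(y)$. Set $\Theta(\rho)=\rho^2\mu(B_\rho)/\mathfrak m(B_\rho)$. Suppose that for some $\rho_*\ge r$,
$$\Theta(\rho)\le\sqrt\varepsilon/\mathcal L\qquad(\rho_*\le\rho\le1).\tag{3.1}$$
This holds for $\rho_*=\frac12$. We show that it implies $\Theta\lesssim\varepsilon$ on the same range, with a constant independent of $\rho_*$.

**Step 1: excess decay.** Let $q=2$ if $n=3$, and $q=1$ if $n=2$. For $\rho_j=\theta^j\ge\rho_*$ we construct affine matrix functions $\ell_j$, starting from $\ell_0=I$. Put
$$a_j=(|G-\ell_j\circ x|^q)^{1/q}_{B_{\rho_j}},\qquad \Gamma_j=\sqrt\varepsilon+\sum_{i\le j}\Theta(\rho_i)/\rho_i .$$
Thus $a_0\lesssim\sqrt\varepsilon$.

Since $\ell_j\circ x$ is harmonic, (F1) shows that $G-\ell_j\circ x$ differs from its harmonic replacement on $B_{\rho_j}$ by $O(\Theta(\rho_j))$ in $L^q$ mean. Applying Lemma 2.3 to the replacement gives $\ell_{j+1}$ with
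$$a_{j+1}\le\tfrac\theta2a_j+C\Theta(\rho_j),\qquad |(\ell_{j+1}-\ell_j)(x(y))|+\rho_j|\nabla(\ell_{j+1}-\ell_j)|\lesssim a_j+\Theta(\rho_j).$$
There are $O(\mathcal L)$ scales, so summation and (3.1) give
$$\sum_{i\le j}\frac{a_i}{\rho_i}+|\nabla\ell_j|\lesssim\Gamma_j,\qquad \sum_{i\le j}\rho_i\Gamma_i\lesssim\sqrt\varepsilon .\tag{3.2}$$
With $G_j=\ell_j(x(y))$, it follows that
$$|G_j-I|\lesssim\sqrt\varepsilon,\qquad (|G-G_j|^q)^{1/q}_{B_{\rho_j}}\lesssim\rho_j\Gamma_j.\tag{3.3}$$
These bounds verify the hypothesis of Lemma 2.3 inductively. That lemma and Lemma 2.2 also give $|\xi(z)|\ge\frac12\mathsf d(y,z)$ on $B\setminus B_{\rho_*}$. Hence, for $\rho\ge\rho_*$, functions supported in $\{|\xi|<\rho/2\}$ pull back to functions supported in $B_\rho$. For such functions, harmonicity of $x$ gives
$$\int G^{ab}\partial_bf(\xi)\,d\mathfrak m=0.\tag{3.4}$$

**Step 2: the case $n=2$.** Let $f\ge0$ be a bump function supported in $\{|\xi|<\frac12\}$ and equal to $1$ near zero. By doubling,
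$$\mathcal V(\rho):=\rho^{-2}\int f(\xi/\rho)\,d\mathfrak m\asymp\rho^{-2}\mathfrak m(B_\rho).$$
For $Y=f(\xi)\xi$, identity (3.4) gives
$$\rho\mathcal V'(\rho)=\rho^{-2}\int(G-I):\nabla Y(\xi/\rho)\,d\mathfrak m=O(\sqrt\varepsilon)\,\mathcal V(\rho).$$
Since $\sqrt\varepsilon\,\mathcal L=o(1)$, we get $\mathcal V\asymp1$. Thus $\Theta\lesssim\mu(B)\lesssim\varepsilon$.

**Step 3: the case $n=3$.** Now $\mathfrak m=c\mathcal H^3$ with $c\asymp1$. The Bishop and Bishop–Gromov inequalities give $\mathfrak m(B_\rho)\asymp\rho^3$. By (F3), $x$ is injective on $B$ and has open image. By properness, the image of $\xi$ contains $\{|\xi|<\frac12\}$. For test functions supported there,
$$\int f(\xi)\sqrt{\det G}\,d\mathfrak m=c\int_{\mathbb R^3}f\,d\xi.\tag{3.5}$$

Let $Y$ be supported in $\{|\xi|<\rho_j/2\}$, with $|\nabla^iY|\le\rho_j^{-i}$ for $i\le3$. We claim the approximate Bianchi identity
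$$\Big|\int\nabla Y:d\mathsf T\Big|\lesssim b_j:=\sqrt\varepsilon\,a_j+(\rho_j\Gamma_j)^2.\tag{3.6}$$
Up to an error $O(\varepsilon\rho_j^2)$, the integral equals
$$-\int\partial_a\partial_b\partial_cY_d\,\big(G^{cd}-\tfrac12\delta^{cd}\operatorname{tr}G\big)G^{ab}\,d\mathfrak m .$$
By (3.4) and (3.5), we may replace the coefficient of $\partial_a\partial_b\partial_cY_d$ by
$$Z(G)=\big(G^{cd}-\tfrac12\delta^{cd}\operatorname{tr}G\big)G^{ab}+\tfrac12\delta^{cd}G^{ab}-G^{cd}\delta^{ab}+\delta^{cd}\delta^{ab}\sqrt{\det G}.$$
Expanding at $I$ shows that $Z(I)=0$ and $DZ(I)=0$. Put $\tilde Z=Z/\sqrt{\det G}$ near $I$, so that $|D\tilde Z(G_j)|\lesssim\sqrt\varepsilon$. By (3.5), we may further subtract
$$\sqrt{\det G}\,\big[\tilde Z(G_j)+D\tilde Z(G_j)(\ell_j\circ x-G_j)\big],$$
because the bracket is affine in $x$. Since $G$ is bounded, the remainder is
$$O\big(|G-G_j|^2+\sqrt\varepsilon\,|G-\ell_j\circ x|\big).$$
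Together with (3.3), this proves (3.6). By (3.2), $\sum b_j\lesssim\varepsilon$.

For $\rho\ge\rho_*$, take $Y=\xi(\rho^2+|\xi|^2)^{-1/2}$. Since $\operatorname{tr}\mathsf T=\mu/2$,
$$\nabla Y:\mathsf T=\frac{\frac12\rho^2\mu+\mathsf R(\xi,\xi)}{(\rho^2+|\xi|^2)^{3/2}}\ge0.$$
Cut $Y$ off within $\{|\xi|\le\frac14\}$ and decompose it into pieces at the scales $\rho_j\ge\rho$. Then (3.6) yields
$$\rho^{-1}\mu(B_\rho)\lesssim\mu(B)+\sum b_j\lesssim\varepsilon .$$
Hence $\Theta\lesssim\varepsilon$.

**Step 4: conclusion.** Since $\varepsilon=o(\sqrt\varepsilon/\mathcal L)$, doubling extends (3.1) to $\max(r,\rho_*/2)$. We can therefore take $\rho_*=r$. This proves (a) and the first part of (b), and gives $\Gamma_j\lesssim\Gamma(y)$ for all admissible $j$.

Part (c) follows by decomposing $Y$ as above, since (3.2) gives $\sum b_j/\rho_j\lesssim\sqrt\varepsilon\,\Gamma(y)$.

Finally choose $j$ with $2r\le\rho_j<2r/\theta$. Harmonic replacement and (F1) give
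$$(|\nabla G|)_{B_r}\lesssim (a_j+\Theta(\rho_j))/\rho_j+|\nabla\ell_j|\lesssim\Gamma(y).$$
This controls $\operatorname{Hess}x$ where $|G-I|\le\frac12$. By (3.3), the rest of $B_r$ has relative measure $O(r\Gamma(y))$. Also $(|\operatorname{Hess}x|^2)_{B_r}\lesssim\Gamma(y)/r$. Cauchy–Schwarz completes (b). ∎

We now construct the correction to the Carleman weight.

**Lemma 3.2.** *Fix a unit vector $\nu\in\mathbb R^n$ and $\kappa\in(0,1]$. There are $\sigma,c>0$ and smooth functions $w=w_k$ on $\mathbb R^n$ such that, at $x(y)$ for every $y\in B_1(o)$,*
$$|w|+|\nabla w|=o(1),\qquad|\nabla^2w|\lesssim\min(\mathcal L\Gamma,\sqrt\varepsilon/r),\qquad|\nabla^3w|\lesssim\Gamma/r,\tag{3.7}$$
*and*
$$\nabla^2w(\nu',\nu')+2b\,\nabla^2w(\nu',e)+\varkappa\,\nabla^2w(e,e)\ge c\Gamma\tag{3.8}$$
*whenever $|\nu'-\nu|,|b|,|\varkappa-\kappa|\le\sigma$ and $e\perp\nu'$ is a unit vector. Constants depend only on $N$ and $\kappa$.*

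*Proof.* Write the left side of (3.8) as $S:\nabla^2w$, and put $\langle\xi\rangle=(r^2+|\xi|^2)^{1/2}$.

If $n=2$, take
$$w(\xi)=\sqrt\varepsilon|\xi|^2+\int_B\langle\xi-x(z)\rangle\,d\mu(z).$$
The kernel is convex, and its Laplacian is at least $\langle\xi\rangle^{-1}$. For small $\sigma$ we have $S\ge cI$. All the assertions follow from Proposition 3.1(a).

Let $n=3$. Let $\mathsf A$ fix $\nu$ and multiply $\nu^\perp$ by $\kappa^{-1/2}$. Set $\tilde{\mathsf T}=\mathsf A\mathsf T\mathsf A$ and
$$\tilde\mu=\operatorname{tr}\tilde{\mathsf T}=\big(\tfrac12(\operatorname{tr}\mathsf A^2)I-\mathsf A^2\big):\mathsf R .$$
The matrix in parentheses has eigenvalues $\kappa^{-1}-\frac12,\frac12,\frac12$. Hence $\tilde\mu\asymp\mu$. Define
$$L(\xi)=1+\log\frac{\langle\xi\rangle}r,\qquad w(\xi)=\sqrt\varepsilon|\xi|^2+\frac12\int_BL\big(\mathsf A(\xi-x(z))\big)^2d\tilde\mu(z).$$
Summing over annuli with Proposition 3.1(a) gives (3.7). In particular, $|w|+|\nabla w|\lesssim\sqrt\varepsilon+\varepsilon\mathcal L^2$.

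The tensor $\mathsf AS\mathsf A$ equals $s(\Pi+S^\circ)$. Here $s\asymp1$, $\Pi$ is the orthogonal projection onto a plane, and $S^\circ=O(\sigma)$ is trace-free on that plane. Use orthonormal coordinates $\xi=(\zeta,h)\in\mathbb C\times\mathbb R$ in which the plane is $\{h=0\}$. Then $S^\circ(\xi,\xi)=\operatorname{Re}(a\bar\zeta^2)$ with $|a|\lesssim\sigma$. From
$$\nabla^2(L^2/2)=\frac L{\langle\xi\rangle^2}\Big(I-\frac{2\,\xi\otimes\xi}{\langle\xi\rangle^2}\Big)+\frac{\xi\otimes\xi}{\langle\xi\rangle^4}$$
we obtain
$$(\Pi+S^\circ):\nabla^2(L^2/2)\ge(1-C\sigma)J-2f,\tag{3.9}$$
where
$$J=\frac{L\,(r^2+h^2)}{\langle\xi\rangle^4}+\frac1{\langle\xi\rangle^2},\qquad f=\frac{L\operatorname{Re}(a\bar\zeta^2)}{\langle\xi\rangle^4}.$$

The function $J$ does not dominate $f$ pointwise. We remove $f$ using the Bianchi identity. Put $L_0=1+\log(|\zeta|/r)$ and $f_0=L_0\operatorname{Re}(a/\zeta^2)$. Choose a smooth $\chi$ equal to $1$ on $[0,\frac12]$ and to $0$ on $[1,\infty)$, and let
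$$Y=\chi\Big(\frac{r^2+h^2}{|\zeta|^2}\Big)\Big(-\frac{aL_0}\zeta-\frac{h^2}2\nabla_\zeta f_0,\ \ hf_0\Big).$$
We claim that
$$\operatorname{sym}\nabla Y=fI+O(\sigma J).$$
Where $\chi\neq1$, this holds because $J\gtrsim L\langle\xi\rangle^{-2}$. Where $\chi=1$, the holomorphic field $-a/\zeta$ has symmetric gradient $\operatorname{Re}(a/\zeta^2)\Pi$. The mixed derivatives cancel, and the $hh$ entry is $f_0$. The remaining terms, and $f-f_0$, are $O(\sigma J)$.

For bounded $\xi$ we have $|\nabla^iY|\lesssim\mathcal L\langle\xi\rangle^{-1-i}$. Cut $Y$ off at unit scale, at a cost $O(\mathcal L\varepsilon)$, and apply Proposition 3.1(c) to $\mathsf AY(\mathsf A\,\cdot)$. Evaluating all kernels at $\mathsf A(x(z)-x(y))$, we get
$$\Big|\int f\,d\tilde\mu\Big|=\Big|\int fI:d\tilde{\mathsf T}\Big|\lesssim\sigma\int J\,d\tilde\mu+\mathcal L\sqrt\varepsilon\,\Gamma(y).$$
Since $\sqrt\varepsilon+\int J\,d\tilde\mu\gtrsim\Gamma(y)$, integrating (3.9) proves (3.8) for small $\sigma$ and large $k$. ∎

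The corrector gives the following estimate, proved in Appendix A. Norms are in $L^2(\mathfrak m)$.

**Proposition 3.3.** *Assume (S). Fix $|\beta|<1$, $Q_0\ge1$, and $\varphi_0(\xi)=\nu\cdot\xi-C_*|\xi|^2$ with $|\nu|=1$. There are $\sigma_1,C_0>0$ with the following property.*

*For every $\alpha\in(0,1)$ there are smooth functions $\tilde\varphi_k$ such that $\tilde\varphi_k-\varphi_0$ and its gradient tend to zero uniformly on $x_k(B_1(o_k))$. Put $\varphi=\tilde\varphi_k\circ x_k$ and*
$$P=e^{\tau\varphi}\Delta e^{-\tau\varphi}-\tau^2\mathfrak q,\qquad\alpha\Lambda\le\tau\le\Lambda,$$
*where $\mathfrak q$ is complex-valued and Lipschitz, with $|\mathfrak q|+|\nabla \mathfrak q|\le Q_0$ on $B_1(o)$. For large $k$, every Lipschitz $v\in D(\Delta)$ supported in $B_{\sigma_1}(o)\cap\{|\mathfrak q-\beta^2|\le\sigma_1\}$ satisfies*
$$\|P^*v\|^2\le C_0\big(\|Pv\|^2+\tau^3\|v\|^2\big),\tag{3.10}$$
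$$\int|G-I|\,|v|^2d\mathfrak m\le o(1)\big(\tau^{-3}\|Pv\|^2+\|v\|^2\big).\tag{3.11}$$

It is essential that $\sigma_1$ and $C_0$ do not depend on $\alpha$.

## 4. Unique continuation on RCD spaces

A *wave* on an open set $\Omega$ is a solution of $\partial_t^2u=\Delta u$ on $\mathbb R\times\Omega$ such that every $\partial_t^ju$, $j\ge0$, is bounded with bounded spatial gradient.

Let $\mathcal G_\lambda$ denote convolution in time with the Gaussian probability density of variance $1/\lambda$. It maps waves to waves and does not increase $\sup|u|$ or $\sup|\nabla u|$. Variances add under composition.

### 4.1. Local propagation

Assume (S), and let $u_k$ be waves on $B_{R_k}(o_k)$ with $|u_k|,|\nabla u_k|\le1$. We use $x_k$ to regard bounded subsets of $\mathbb R^n$ as subsets of a fixed large ball in $X_k$.

Call a point of $\mathbb R\times\mathbb R^n$ *quiet* if, for some $c,c'>0$, we have
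$$|\mathcal G_{c\Lambda_k}u_k|\le e^{-c'\Lambda_k}$$
on a fixed neighborhood for all large $k$. Quiet points form an open set $\mathcal Q$.

By the Gaussian tail bound, $c$ can be decreased after shrinking the neighborhood and changing $c'$. Hence one pair $c,c'$ works near any compact subset of $\mathcal Q$. The spatial gradient is also exponentially small there. To see this, use $|\Delta\mathcal G_{c\Lambda}u|\lesssim\Lambda$ and apply (F1) on balls of radius $e^{-c'\Lambda/2}$.

**Lemma 4.1.** *Let $\Phi$ be $C^2$ near $z_0\in\mathbb R\times\mathbb R^n$, with $|\nabla_\xi\Phi(z_0)|>|\partial_t\Phi(z_0)|$. If $\{\Phi>\Phi(z_0)\}$ is quiet near $z_0$, then $z_0$ is quiet.*

*Proof.* **Step 1: a transform in time.** Recenter so that $z_0=0$. We may replace $\Phi$ by
$$\Phi=\varphi_0(\xi)-\beta t-\varrho t^2/2,\qquad\varphi_0=\nu\cdot\xi-C_*|\xi|^2,$$
so that $\{\Phi\ge0\}\setminus\{0\}$ is quiet near zero. Here $|\nu|=1$, $|\beta|<1$, $\varrho\ge0$, and exactly one of $\beta,\varrho$ is nonzero. If $\partial_t\Phi(0)\ne0$, this follows by writing the surface as a graph over $\xi$. Otherwise it follows from Taylor's formula.

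Take $\sigma_1,C_0$ from Proposition 3.3, with $Q_0$ large in terms of $N,\varrho,C_*$. Let $s>0$ be small in terms of these data. Choose a cut-off $\chi(t,\xi)$ supported in $\{|t|+|\xi|<s\}$ and equal to $1$ near zero. For some $c_0\in(0,s)$, the compact set
$$\operatorname{supp}\nabla\chi\cap\{\Phi\ge-5c_0\}$$
is quiet. Replace $u$ by some $\mathcal G_{c\Lambda}u$, and $\Lambda$ by a small fixed multiple of itself. We may then assume $|u|+|\nabla u|\le e^{-\Lambda}$ near this set. Everything below holds uniformly for small time translates of $u$.

Define the entire function
$$V(\lambda)=\int e^{-\lambda(\beta t+\varrho t^2/2)}\chi(t,x)\,u(t,\cdot)\,dt.$$
Integration by parts gives
$$\Delta V=\lambda^2\beta^2V-\varrho(2\lambda^2\partial_\lambda V+\lambda V)+E(\lambda),\tag{4.1}$$
where $E$ involves only $u$ and $\nabla u$ on $\operatorname{supp}\nabla\chi$.

Fix $\alpha\in(0,1)$, and let $\varphi$ be the weight of Proposition 3.3. On the half-disc $\{\operatorname{Re}\lambda\ge0,\ |\lambda|\le\Lambda\}$,
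$$\mathcal N(\lambda):=\log\|e^{\lambda\varphi}V(\lambda)\|\le3s\operatorname{Re}\lambda+C,\qquad\|e^{\lambda\varphi}E(\lambda)\|\le C\Lambda e^{-4c_0\operatorname{Re}\lambda}.\tag{4.2}$$
The function $\mathcal N$ is subharmonic.

**Step 2: a barrier.** Choose a smooth $g\ge0$ on $[-\frac\pi2,\frac\pi2]$ such that $g''+g\le-3$ for $|\vartheta|\ge\sigma_1/10$. On that set one can take a large multiple of $\sin(3|\vartheta|/2)$. For small $\omega>0$, put
$$\mathcal B(\lambda)=\alpha\Lambda-2c_0\operatorname{Re}\lambda+12s\,\Lambda^{-\omega}|\lambda|^{1+\omega}\big(\cos\vartheta+\omega g(\vartheta)\big),\qquad\vartheta=\arg\lambda.$$
On the half-disc,
$$|\nabla\mathcal B|\lesssim s,\qquad|\nabla^2\mathcal B|\lesssim\omega/|\lambda|.$$
Moreover $\mathcal B$ is strictly superharmonic where $|\vartheta|\ge\sigma_1/10$, because the angular factor of its Laplacian is $\omega(g''+g+2\cos\vartheta)+O(\omega^2)$.

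We claim that for a sufficiently small $\omega$, independent of $\alpha$,
$$\mathcal N\le\mathcal B\quad\text{on the half-disc, for large }k.\tag{4.3}$$
By (4.2), this holds where $\operatorname{Re}\lambda\le\alpha\Lambda$ and where $|\lambda|\ge\Lambda/2$. If (4.3) fails, $\mathcal N-\mathcal B$ therefore has a positive maximum at a point $\lambda_*$ with
$$\tau:=\operatorname{Re}\lambda_*\ge\alpha\Lambda,\qquad|\lambda_*|\le\Lambda/2,\qquad|\arg\lambda_*|\le\sigma_1/10 .$$

**Step 3: excluding the maximum.** Put $p_1=2\partial_\lambda\mathcal B(\lambda_*)=O(s)$ and
$$W(\lambda)=e^{\lambda\varphi-p_1(\lambda-\lambda_*)-\mathcal N(\lambda_*)}V(\lambda).$$
Then $\|W(\lambda_*)\|=1$, and
$$\|W(\lambda)\|\le e^{C\omega|\lambda-\lambda_*|^2/\tau}\qquad(|\lambda-\lambda_*|\le\tau/2).$$
Cauchy's estimates on the circle of radius $\sqrt{\tau/\omega}$ give, at $\lambda_*$,
$$\|W'\|\lesssim\sqrt{\omega/\tau},\qquad\|W''\|\lesssim\omega/\tau.\tag{4.4}$$
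Equation (4.1) becomes
$$\mathcal PW=-2\varrho\lambda^2W'+\hat E,\qquad\mathcal P=e^{\lambda\varphi}\Delta e^{-\lambda\varphi}-Q,\tag{4.5}$$
where $Q=\lambda^2\beta^2+2\varrho\lambda^2(\varphi-p_1)-\varrho\lambda$. Since $\mathcal N(\lambda_*)\ge-2c_0\tau$, both $\hat E$ and $\hat E'$ are exponentially small at $\lambda_*$.

At $\lambda_*$, multiplication by $e^{i\varphi\operatorname{Im}\lambda_*}$ conjugates $\mathcal P$ to the operator $P$ of Proposition 3.3, with $\mathfrak q=Q/\tau^2$. For small $s$, the support conditions of that proposition hold. By (4.4), (4.5) and (3.10),
$$\|\mathcal PW\|+\|\mathcal P^*W\|\lesssim\tau^{3/2}.$$
Differentiate (4.5) in $\lambda$ and pair with $W$. This gives
$$|\langle\mathcal P'W,W\rangle|\le\|W'\|\|\mathcal P^*W\|+C\tau\|W'\|+C\tau^2\|W''\|+o(1)\lesssim\sqrt\omega\,\tau.\tag{4.6}$$

On the other hand,
$$\mathcal P'=-2\langle\nabla\varphi,\nabla\cdot\rangle-\Delta\varphi+2\lambda|\nabla\varphi|^2-Q',$$
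and the first two terms together are skew-symmetric. By (3.11),
$$\int|\nabla\varphi|^2|W|^2d\mathfrak m=1+O(s)+o(1).$$
Thus, for small $s$,
$$\operatorname{Re}\langle\mathcal P'W,W\rangle=\tau\big(2-2\beta^2+O(s)+o(1)\big)\ge(1-\beta^2)\tau.$$
The constant in (4.6) is independent of $\omega$ and $\alpha$. Taking $\omega$ small gives a contradiction and proves (4.3).

**Step 4: returning to the wave.** Choose $c_1>0$ small, put $\lambda_1=c_1\Lambda$, and take $\alpha=c_0^2c_1/32$. On a small fixed ball $B'$ about $o$, where $|\varphi|\le c_0$, estimate (4.3) gives
$$\|V(\lambda)\|_{L^2(B')}\le\exp\big(-c_0\operatorname{Re}\lambda+c_0^2\lambda_1/16\big)\qquad(\operatorname{Re}\lambda\ge0,\ |\lambda|\le\lambda_1).\tag{4.7}$$
If $\varrho\ne0$, take $\lambda=\lambda_1$. This shows that a Gaussian average of $\chi u$ is exponentially small.

If $\beta\ne0$, put $\lambda_2=\lambda_1/4$ and use the identity
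$$\int e^{-\lambda_2\beta^2t^2/2}\chi u\,dt=\frac1{\sqrt{2\pi\lambda_2}}\int_{\mathbb R}e^{\lambda^2/2\lambda_2}V(\lambda)\,db,\qquad\lambda=c_0\lambda_2+ib.$$
By (4.7), the part $|\lambda|\le\lambda_1$ contributes $O(e^{-c_0^2\lambda_2/4})$. On the rest, $|b|\ge3\lambda_2$ and $\|V\|\lesssim e^{\lambda_2}$. Its contribution is therefore also exponentially small.

In both cases, removing $\chi$ causes an exponentially small error. Hence some $\mathcal G_{c\Lambda}u(0,\cdot)$ is exponentially small in $L^2(B')$. By the Lipschitz bound and doubling, it is exponentially small uniformly on $\frac12B'$. Applying this to the time translates shows that zero is quiet. ∎

**Proposition 4.2.** *For $\eta\in(0,\frac1{10})$ there are $R\geq 10$ and $c\in(0,1)$, depending on $\eta$ and $N$, with the following property. Assume $n=2$ or $n=N=3$. Let $\Lambda\ge R$, and suppose $B_{Rs}(o)$ carries a $(c/\log\Lambda)^2$-chart. Let $u$ be a wave on this ball with $|u|\le1$ and $|\nabla u|\le1/s$. If*
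$$|u|\le e^{-\Lambda}\quad\text{on }\{|t|\le(1+\eta)s\}\times B_{\eta^2s}(o),$$
*then*
$$|\mathcal G_{c\Lambda/s^2}u(0,\cdot)|\le3e^{-c^2\Lambda}\quad\text{on }B_{(1+\eta/2)s}(o).$$

*Proof.* Rescale to $s=1$. If the assertion fails, take counterexamples with $R=k$ and $c=c_k=k^{-N-1}$. After normalizing the measures and halving the balls, they satisfy (S).

The segment $\{|t|<1+\eta,\ \xi=0\}$ is quiet. For small $\delta>0$, let
$$h(t,\xi)=|\xi|+(1-\delta)\sqrt{t^2+\delta^2}.$$
Suppose the minimum of $h$ on the complement of $\mathcal Q$ is less than $(1-\delta)(1+\eta)$. It is then attained at a point with $\xi\neq0$, and Lemma 4.1 with $\Phi=-h$ gives a contradiction. Letting $\delta\to0$, we conclude that $\{|t|+|\xi|<1+\eta\}\subset\mathcal Q$.

There are therefore fixed $c',c'',d>0$ such that $|\mathcal G_{c'\Lambda}u|\le e^{-c''\Lambda}$ on $[-d,d]\times B_{1+\eta/2}(o)$. At time zero, further Gaussian averaging gives
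$$|\mathcal G_{c_k\Lambda}u|\le e^{-c''\Lambda}+2e^{-c_k\Lambda d^2/2}\le3e^{-c_k^2\Lambda}$$
for large $k$. This is a contradiction. ∎

### 4.2. Charts along geodesics

**Lemma 4.3.** *Let $X$ be a compact $\mathrm{RCD}(K,N)$ space. For almost every pair of points, the connecting unit-speed geodesic $\gamma:[0,l]\to X$ has the following property. There are $s_0>0$ and $F\in L^{3/2}(0,l)$, $F\ge1$, such that for almost every $t$ and all $s\le s_0$, the ball $B_s(\gamma(t))$ carries an $(sF(t))^2$-chart.*

*Proof.* Consider the balls with rational radii and centers in a fixed countable dense set. For each such ball and each rational $\eta\in(0,1)$, choose an $\eta$-chart if one exists. Enumerate these charts as $x_i$, on balls $B_i$ of radii $\rho_i$. Call $z\in\frac14B_i$ *good for $x_i$* if
$$|(G_i)_{B_s(z)}-I|\le\tfrac14\qquad\text{for all }s\le\rho_i/8.$$

Let $Z$ be the set of regular points that are good for no chart. We first show that almost every geodesic avoids $Z$.

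Suppose $x_i$ is an $\eta$-chart with $\eta$ small. At each $z\in Z\cap\frac14B_i$, telescoping the Poincaré inequality gives a radius $s\le\rho_i/8$ with
$$s^2(|\nabla G_i|^2)_{B_s(z)}\ge c\,s/\rho_i .$$
By Vitali's lemma and (F2), we can cover $Z\cap\frac14B_i$ by balls $B_{s_j}$ centered in $Z$ such that
$$\sum_j\frac{\mathfrak m(B_{s_j})}{s_j}\lesssim\rho_i\int_{\frac12B_i}|\nabla G_i|^2d\mathfrak m\lesssim\eta\,\frac{\mathfrak m(B_i)}{\rho_i}.$$
The same construction applies to any subset of $Z$.

Every sufficiently small ball about a regular point lies in $\frac14B_i$ for such a chart of comparable radius. Fix $\eta$ small, and let $Z_m$ consist of the points of $Z$ where this holds at all radii below $1/m$. Any cover of $Z_m$ by small balls centered in $Z_m$ can then be refined so that $\sum\mathfrak m(B_{s_j})/s_j$ is halved. By doubling, the radii are also at least halved. Iterating gives covers with arbitrarily small sum and radii.

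Apply the segment inequality to $\sum s_j^{-1}1_{B_{2s_j}}$. It follows that almost every geodesic avoids each $Z_m$, and hence $Z$. By (F4), every point of almost every geodesic is therefore good for some chart.

For $z\in\frac14B_i$, let
$$M_i(z)=1+\sup_{s\le\rho_i/8}\frac{|\Delta G_i|(B_s(z))}{\mathfrak m(B_s(z))}.$$
The weak $L^1$ maximal inequality gives $M_i^{3/4}\in L^1$. By the segment inequality, $M_i^{3/4}$ is integrable along almost every geodesic, for all $i$.

Fix such a geodesic, and suppose $\gamma(t_0)$ is good for $x_i$. By (F2), $(|\nabla G_i|^2)_{B_s(z)}\lesssim M_i(z)$. Chaining balls along $\gamma$ and using the Poincaré inequality gives
$$|(G_i)_{B_s(\gamma(t))}-(G_i)_{B_s(\gamma(t_0))}|\lesssim\int_JM_i^{1/2}\circ\gamma ,$$
where $J$ is the $s$-neighborhood in $[0,l]$ of the interval between $t$ and $t_0$. Thus $\bar G=(G_i)_{B_s(\gamma(t))}$ satisfies $|\bar G-I|\le\frac12$ for $t$ near $t_0$ and all small $s$.

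By the Poincaré inequality, $\bar G^{-1/2}x_i$ is then a $Cs^2M_i(\gamma(t))$-chart on $B_s(\gamma(t))$. Finitely many such neighborhoods cover $[0,l]$, which proves the lemma. ∎

### 4.3. Proof of Theorem 1.3

The case of a point is trivial. If $n=1$, replace $X$ by $X\times S^1$. We may thus assume $n=2$ or $n=N=3$.

Let $u$ be a wave on $\Omega$, normalized by $|u|,|\nabla u|\le1$, which vanishes on $(-T,T)\times U$. Let $\gamma:[0,l]\to\Omega$ be a geodesic as in Lemma 4.3, with $\gamma(0)\in U$. We claim that
$$u(t,\gamma(l))=0\qquad(|t|<T-l).\tag{4.8}$$

Extend $F$ by zero and put $\tilde F=(\mathcal MF^{3/2})^{2/3}$, where $\mathcal M$ is the maximal operator on $\mathbb R$. Then $\tilde F\ge F$ almost everywhere, and $\tilde F$ is an $A_1$ weight with an absolute constant [CR]. In particular it is locally integrable. There is also an absolute $D_0$ such that adjacent intervals whose $\tilde F$-masses differ by a factor at most two have lengths differing by a factor at most $D_0$.

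Fix a small $\eta\le1/(2D_0)$, and take $R,c$ from Proposition 4.2. For large $\Lambda_0$, define
$$\Lambda_i=(c^2/2)^i\Lambda_0,\qquad t_0=0,\qquad\int_{t_i}^{t_{i+1}}\tilde F=\frac{c_1}{\log\Lambda_i},\qquad s_i=t_{i+1}-t_i,$$
where $c_1=c_1(\eta,N)>0$ is small. Let $I$ be the last index with $t_I\le l$.

Since $\log\Lambda_i$ is an arithmetic progression, divergence of the harmonic series shows that $I$ is reached with
$$\log\Lambda_I\ge c_2\log\Lambda_0.$$
Here $c_2>0$ depends only on $\eta$, $N$ and $\int_0^l\tilde F$. As $\Lambda_0\to\infty$, we therefore have $\Lambda_I\to\infty$, $\max_{i\le I}s_i\to0$ and $t_I\to l$. Also $s_{i+1}\le D_0s_i$.

For $i<I$, there is a point $t'\in[t_i,t_{i+1}]$ to which Lemma 4.3 applies and at which $s_iF(t')\le2c_1/\log\Lambda_i$. Restrict the chart on $B_{2Rs_i}(\gamma(t'))$ to $B_{Rs_i}(\gamma(t_i))$. If $c_1$ is small, the restriction is a $(c/\log\Lambda_i)^2$-chart.

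Put $u_0=u$ and $u_{i+1}=\mathcal G_{c\Lambda_i/s_i^2}u_i$. Applying Proposition 4.2 to time translates gives, by induction,
$$|u_i|\le e^{-\Lambda_i}\quad\text{on }\{|t|\le T-\eta-(1+\eta)t_i\}\times B_{\eta^2s_i}(\gamma(t_i)),\qquad i\le I.$$
Indeed, $3e^{-c^2\Lambda_i}\le e^{-\Lambda_{i+1}}$, and $B_{\eta^2s_{i+1}}(\gamma(t_{i+1}))\subset B_{(1+\eta/2)s_i}(\gamma(t_i))$.

The total variance $\sum_{i<I}s_i^2/(c\Lambda_i)$ tends to zero. Thus $u_I\to u$ uniformly as $\Lambda_0\to\infty$. Letting $\Lambda_0\to\infty$, and then $\eta\to0$, proves (4.8).

For part (1), apply (4.8) on small balls to $\cos(\sqrt\lambda\,t)f$. It shows that the interior of $\{f=0\}$ is relatively closed, so $f\equiv0$.

For part (2), first convolve $u$ in time with a compactly supported mollifier. The polynomial bounds on eigenfunctions [HL, §2.3] show that $\partial_tu$ is then a wave on $X$. By (4.8) and continuity, $\partial_tu$ vanishes on the double cone, with $T$ reduced by the width of the mollifier. Hence $u(0)$ is harmonic on the base of that cone and vanishes on $U$. Each component of the base meets $U$, so part (1) gives $u=0$ on the cone. Letting the width tend to zero completes the proof. ∎

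## 5. Inverse problem for the heat kernel

We first show that a map preserving the heat kernel is open. This requires no restriction on dimension.

**Lemma 5.1.** *Let $X_1,X_2$ be compact $\mathrm{RCD}(K,N)$ spaces, and let $\psi:V\to X_2$ preserve the heat kernel. If $B=B_R(y)$ has closure in $V$, then $\psi:B\to B_R(\psi(y))$ is a measure-preserving isometry onto its target.*

*Proof.* By Varadhan's asymptotics, $\psi$ preserves distances. Let $h_t$ denote the heat flow. For bounded $f$ on $B$, the semigroup law gives
$$\|h_t\psi_\#(f\mathfrak m_1)\|_{L^2(\mathfrak m_2)}=\|h_tf\|_{L^2(\mathfrak m_1)}.$$
Letting $t\to0$, we find that $\psi_\#(f\mathfrak m_1)$ has an $L^2$ density of norm $\|f\|$. Write $\psi_\#(\mathfrak m_1|_B)=\varrho\,\mathfrak m_2$. Since $f$ is arbitrary, $\varrho^2=\varrho$. Thus $\varrho=1_E$ for some $E\subset\psi(\bar B)$.

Conservation of heat now gives
$$\int_{X_2\setminus E}p_{X_2}(\psi(y),\cdot,t)\,d\mathfrak m_2=\int_{X_1\setminus B}p_{X_1}(y,\cdot,t)\,d\mathfrak m_1\le e^{-(R^2-o(1))/4t}.$$
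By the Gaussian lower bound, $B_R(\psi(y))\setminus E$ is null. Since $\psi(\bar B)$ is closed and $\psi$ preserves distances, the lemma follows. ∎

*Proof of Theorem 1.2.* Fix $B$ as in Lemma 5.1. The two spaces have the same essential dimension, so Theorem 1.3 applies to both. We use the Boundary Control method, in an algebraic form close to that of [Be].

For open $U\subset X_i$ and $T>0$,
$$\overline{\operatorname{span}}\{\cos(t\sqrt{-\Delta})f:\ f\in L^2(U),\ |t|<T\}=L^2(\{\mathsf d(\cdot,U)<T\}).\tag{5.1}$$
One inclusion is finite speed of propagation [HL, Thm. 3.4]. For the other, if $g$ is orthogonal to the left side, then $\cos(t\sqrt{-\Delta})g$ vanishes on $(-T,T)\times U$. Theorem 1.3 shows that $g$ is orthogonal to the right side.

For $f,g\in L^2(B)$, the functions $\langle h_tf,g\rangle$ agree in the two spaces after transport by $\psi$. The corresponding spectral measures therefore agree. Hence
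$$\mathsf U\big(F(-\Delta_1)f\big)=F(-\Delta_2)(f\circ\psi^{-1}),\qquad f\in L^2(B),\quad F\text{ bounded and Borel},$$
defines an isometry intertwining the Laplacians. By (5.1) with large $T$, it extends to a unitary map $L^2(X_1)\to L^2(X_2)$.

Apply (5.1) with $U$ a small ball about $y\in B$. It shows that $\mathsf U$ maps $L^2(B_\rho(y))$ onto $L^2(B_\rho(\psi(y)))$ for every $\rho$. Thus $\mathsf U$ conjugates multiplication by $\mathsf d(y,\cdot)$ to multiplication by $\mathsf d(\psi(y),\cdot)$.

Distance functions from an open set separate points. Otherwise, a geodesic segment inside that set would have two different minimizing continuations, contrary to (F4). By Stone–Weierstrass and Gel'fand duality, there is a homeomorphism $\Psi:X_1\to X_2$ such that
$$\mathsf U(fg)=(f\circ\Psi^{-1})\,\mathsf Ug\quad(f\in C(X_1)),\qquad\mathsf d(\psi(y),\Psi(z))=\mathsf d(y,z)\quad(y\in B).$$
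In particular $\Psi=\psi$ on $B$.

The function $\mathsf U1$ is harmonic, hence constant. Testing with $f\in C_c(B)$ shows that $\mathsf U1=1$. Therefore $\mathsf Uf=f\circ\Psi^{-1}$, and $\Psi$ preserves the measures and the heat kernels. By Varadhan's asymptotics, $\Psi$ is an isometry.

For $z\in V$, the points $\psi(z)$ and $\Psi(z)$ have the same distances to all points of $\psi(B)$, so they coincide. The same argument proves uniqueness. ∎

## 6. Continuity of Gel'fand's inverse problem under a lower Ricci bound

*Proof of Theorem 1.1.* Suppose the theorem fails for some $\epsilon$, with $\delta_k\to0$ and maps $\psi_k:B_r(y_k)\to M_2^k$. Divide both volume measures by $\operatorname{Vol}(M_1^k)$. This leaves (1.1) unchanged. The on-diagonal Gaussian bounds at $t=1$ show that $\operatorname{Vol}(M_1^k)$ and $\operatorname{Vol}(M_2^k)$ are uniformly comparable.

After passing to a subsequence, $M_i^k$ converges in the measured sense to a compact $\mathrm{RCD}(K,3)$ space $X_i$, possibly a point. We may also assume that $y_k\to y$ and that the graphs of $\psi_k$ converge to a closed relation $Z\subset X_1\times X_2$. Its first projection is $\overline{B_r(y)}$.

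Convergence of heat kernels [AHT] gives
$$p_{X_1}(z_1,z_1',t)=p_{X_2}(z_2,z_2',t)\qquad\text{for }(z_1,z_2),(z_1',z_2')\in Z,\quad0<t\le1.$$
By analyticity, this holds for all $t>0$. By Varadhan's asymptotics, $Z$ is the graph of a distance-preserving map $\psi$. Theorem 1.2 extends $\psi$ to a unique isometry $\Psi:X_1\to X_2$.

Transport $\Psi$ to the manifolds and redefine it to be $\psi_k$ on $B_r(y_k)$. By convergence of the graphs, this gives $o(1)$-approximations extending $\psi_k$. Conversely, any sequence of $\delta_k$-approximations extending $\psi_k$ subconverges to an isometry extending $\psi$, hence to $\Psi$. Both conclusions of the theorem therefore hold for large $k$, a contradiction. ∎

## Appendix A. Proof of Proposition 3.3

Put $\kappa=1-\beta^2$. Let $M$ and $A$ be large constants, to be chosen in this order. Set
$$r=\frac M{\alpha\Lambda},\qquad\tilde\varphi=\varphi_0+Aw,$$
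with $w$ from Lemma 3.2. Then $M\le r\tau\le M/\alpha$. Implicit constants are independent of $\alpha,M,A$, while $C_{M,\alpha}$ may depend on $M$ and $\alpha$. Terms $o(1)$ refer to $k\to\infty$ with all three parameters fixed.

Write $\nu'=\nabla\tilde\varphi\circ x$ and $H=A\nabla^2w\circ x$. By (3.7) and Proposition 3.1(a),
$$\Gamma+|H|=o(\tau),\qquad|H|+|H|^2=o(1)\tau\Gamma,\qquad|\nabla H|\lesssim(A/M)\tau\Gamma.\tag{A.1}$$
All integrals are with respect to $\mathfrak m$. Put
$$\mathfrak e(v)=|\nabla v|^2+\tau^2|v|^2,\qquad\mathcal E=\|Pv\|^2+\tau^3\|v\|^2,\qquad\mathcal T=\tau\int\Gamma\,\mathfrak e(v).$$
Taking the real part of $\langle Pv,v\rangle$ gives $\tau\int\mathfrak e(v)\lesssim\mathcal E$.

**Step 1: the rough terms.** Let $f=|\operatorname{Hess}x|+|H||G-I|$. We show that
$$\tau\int f\,\mathfrak e(v)\le C_{M,\alpha}\mathcal T+C\|Pv\|^2.\tag{A.2}$$
By Proposition 3.1(b) and (3.7),
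$$(f)_{B_r(y)}\lesssim(1+A\mathcal L\sqrt\varepsilon)\Gamma(y)\lesssim\Gamma(y).$$

Cover $\operatorname{supp}v$ by balls $D$ of radius $c/\tau$, with $c$ small and with bounded overlap of the balls $4D$. If $y$ is the center of $D$, put $V=e^{-\tau(\varphi-\varphi(y))}v$. On $4D$ we have $\mathfrak e(V)\asymp\mathfrak e(v)$ and
$$(\Delta-\tau^2\mathfrak q)V=F,\qquad|F|\asymp|Pv|.$$
For small $c$, the Dirichlet problem on $4D$ is coercive. Write $V=V_1+V_2$, where $V_2\in H_0^{1,2}(4D)$ solves the equation with right side $F$. Coercivity and Bochner's inequality give
$$\tau\|\mathfrak e(V_2)^{1/2}\|_{L^2(4D)}+\|\operatorname{Hess}V_2\|_{L^2(2D)}\lesssim\|F\|_{L^2(4D)}.$$
Interior estimates for the homogeneous equation give
$$\sup_D\mathfrak e(V_1)\lesssim\tau^2(|V_1|^2)_{4D}.$$
Since $(f)_D\le C_{M,\alpha}\Gamma(y)$ and $\Gamma=o(\tau)$, the contribution of $V_1$ is at most
$$C_{M,\alpha}\tau^3\int_{4D}\Gamma|v|^2+o(1)\|F\|^2.$$

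To treat $V_2$, test the Bochner inequality for $\operatorname{tr}G$ with $g^2$, where $g$ has compact support. Using $|\nabla G|\lesssim|\operatorname{Hess}x|$, we obtain
$$\int|\operatorname{Hess}x|^2g^2\lesssim\int(|\nabla g|^2+g^2).$$
Take $g=\chi\,\mathfrak e(V_2)^{1/2}$, where $\chi$ is a cut-off between $D$ and $2D$. Then $\|\nabla g\|+\tau\|g\|\lesssim\|F\|$. Cauchy–Schwarz and $|H|=o(\tau)$ give $\tau\int fg^2\lesssim\|F\|^2$. Summing over $D$ proves (A.2).

The same decomposition, with $(|G-I|)_{B_r}\lesssim\sqrt\varepsilon$, gives
$$\int|G-I||v|^2\le C_{M,\alpha}\sqrt\varepsilon\,\|v\|^2+C\tau^{-4}\|Pv\|^2.$$
This proves (3.11).

**Step 2: the commutator.** Put
$$\mathsf W=|\nabla\varphi|^2-\operatorname{Re}\mathfrak q,\qquad\mathcal S=\Delta+\tau^2\mathsf W,\qquad\mathcal A=2\tau\langle\nabla\varphi,\nabla\cdot\rangle+i\tau^2\operatorname{Im}\mathfrak q .$$
Then
$$P=\mathcal S-\mathcal A-\tau\Delta\varphi,\qquad P^*=\mathcal S+\mathcal A+\tau\Delta\varphi .$$
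Since $|\Delta\varphi|\lesssim1+|H|$, estimate (A.1) gives
$$\|\tau\Delta\varphi\,v\|^2\lesssim\mathcal E+o(1)\mathcal T.\tag{A.3}$$
Both $\varphi$ and $v$ are Lipschitz with $L^2$ Hessians. Integration by parts, as in Hörmander's classical computation, therefore gives
$$\begin{aligned}-2\operatorname{Re}\langle\mathcal Sv,\mathcal Av\rangle={}&4\tau\int\big(\operatorname{Hess}\varphi(\nabla v,\nabla\bar v)+\tau^2\operatorname{Hess}\varphi(\nabla\varphi,\nabla\varphi)|v|^2\big)\\&-2\tau\int\Delta\varphi\,\big(|\nabla v|^2-\tau^2\mathsf W|v|^2\big)+O(\mathcal E).\end{aligned}$$
Let $Dv=(\langle\nabla x^a,\nabla v\rangle)_a\in\mathbb C^n$ and $\mathfrak p=|\nabla v|^2-\tau^2\mathsf W|v|^2$. By the chain rule, the right side equals
$$\tau\int\big(4H(Dv,\overline{Dv})+4\tau^2H(\nu',\nu')|v|^2-2(\operatorname{tr}H)\,\mathfrak p\big)+O\Big(\mathcal E+\tau\int f\,\mathfrak e(v)\Big).\tag{A.4}$$

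**Step 3: positivity.** Define
$$b=-\frac{\operatorname{Im}\mathfrak q}{2|\nu'|^2},\qquad\varkappa=|\nu'|^2-\operatorname{Re}\mathfrak q-b^2|\nu'|^2.$$
On $\operatorname{supp}v$, we have $|b|+|\varkappa-\kappa|+|\nu'-\nu|\lesssim\sigma_1$. If $Z$ is the component of $Dv$ orthogonal to $\nu'$, then
$$Dv=Z+i\tau bv\,\nu'+\frac{\mathcal Av}{2\tau|\nu'|^2}\,\nu'.$$
The tangent module has dimension $n$, so $|Dv|^2=|\nabla v|^2+O(|G-I|\,\mathfrak e(v))$. Put
$$\mathfrak r=|G-I|\,\mathfrak e(v)+\tau^{-1}|\mathcal Av|\,\mathfrak e(v)^{1/2}.$$
Then
$$\mathfrak p=|Z|^2-\varkappa\tau^2|v|^2+O(\mathfrak r),\qquad\mathfrak e(v)\lesssim|Z|^2+\tau^2|v|^2+\mathfrak r.\tag{A.5}$$

Let $h$ be the least eigenvalue of the restriction of $H$ to $\nu'^\perp$. On this subspace put $H^+=H-hI\ge0$, and set $m=H(\nu',\nu')+\varkappa h$. For small $\sigma_1$, inequality (3.8) gives $m\ge cA\Gamma$. Varying the two scalar parameters in (3.8) also gives
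$$|h|+|H(\nu',\nu')|\lesssim m,\qquad|H(\nu',e)|\lesssim m+H^+(e,e)\quad(e\perp\nu',\ |e|=1).$$
Let $e_1$ be a unit null vector of $H^+$. For real $Z\perp\nu'$, apply the last inequality to $e_1$ and to the direction of $Z\pm te_1$, choosing the sign so that $|Z\pm te_1|\ge t$. Optimizing in $t>0$ yields
$$|H(\nu',Z)|\lesssim m|Z|+\sqrt{mH^+(Z,\bar Z)}.$$
This estimate extends to complex $Z$ by taking real and imaginary parts. Consequently, replacing $Z$ by $Z+i\tau bv\nu'$ changes $H(Z,\bar Z)$ by at most
$$C|b|\big(H^+(Z,\bar Z)+m|Z|^2+m\tau^2|v|^2\big).$$
We also have the identity
$$h|Z|^2+\tau^2H(\nu',\nu')|v|^2=\frac m2\Big(\frac{|Z|^2}\varkappa+\tau^2|v|^2\Big)+\Big(h-\frac m{2\varkappa}\Big)\big(|Z|^2-\varkappa\tau^2|v|^2\big).$$
Fix $\sigma_1$ small enough to absorb the terms containing $b$. By (A.5), the integrand in (A.4) is at least
$$cA\Gamma\,\mathfrak e(v)+\vartheta\,\mathfrak p-C|H|\,\mathfrak r,\qquad\vartheta=4h-\frac{2m}\varkappa-2\operatorname{tr}H.\tag{A.6}$$

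**Step 4: absorption.** The function $\vartheta$ is Lipschitz near $\operatorname{supp}v$. By (A.1),
$$|\vartheta|\lesssim|H|,\qquad|\nabla\vartheta|\lesssim|\nabla H|+|H|+|H|^2\lesssim(A/M+o(1))\tau\Gamma.$$
Since
$$\int\vartheta\,\mathfrak p=-\operatorname{Re}\int\big(\vartheta\bar v\,\mathcal Sv+\bar v\langle\nabla\vartheta,\nabla v\rangle\big),$$
Young's inequality gives
$$\tau\Big|\int\vartheta\,\mathfrak p\Big|\le\tfrac12\|\mathcal Sv\|^2+(CA/M+o(1))\mathcal T .$$
Similarly,
$$C\tau\int|H|\,\mathfrak r\le\tfrac12\|\mathcal Av\|^2+o(1)\mathcal T+C\tau\int f\,\mathfrak e(v).$$
Expand $\|(\mathcal S-\mathcal A)v\|^2$ and combine (A.2), (A.3), (A.4) and (A.6). We obtain
$$\tfrac12\|\mathcal Sv\|^2+\tfrac12\|\mathcal Av\|^2+\big(cA-CA/M-C_{M,\alpha}-o(1)\big)\mathcal T\le C\mathcal E .$$
Choose $M$ large, then $A$ large, and finally $k$ large, so that the coefficient of $\mathcal T$ is at least one. The constant on the right is independent of $\alpha$. The formula for $P^*$ and (A.3) now give (3.10). ∎
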